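\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}_{_\Sigma}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathbb{II}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Flux}{Flux}

\begin{document}

\title[The Penrose inequality at Ricci-flat ends]{Mass, $p$-capacitary functions, and the Penrose inequality at Ricci-flat ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider manifolds of dimension $n\ge3$ with weakly trapped boundary that are asymptotic to a Ricci-flat space of Euclidean volume growth.

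We first show that the mass of such a manifold can be lowered by the full Penrose term, up to an arbitrarily small error, without changing the sign of the scalar curvature. The Penrose inequality therefore holds wherever the positive mass theorem does. The proof uses one $p$-capacitary function and one linear equation. It involves no flow and no area-minimizing hypersurface.

We then obtain the sharp Riemannian Penrose inequality, in all dimensions, for spin manifolds whose model at infinity has a parallel spinor. This covers ALE and quasi-ALE ends, Calabi--Yau, $G_2$ and $Spin(7)$ cones, and models with singular tangent cones. The equality case is settled by showing that the mass-to-capacity ratio is at least one.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M^n,g)$ be asymptotically flat, with nonnegative scalar curvature and outermost minimal boundary $\Sigma$. The Riemannian Penrose inequality bounds its ADM mass $\m$ from below:
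\begin{equation}\label{eq-RPI}
\m\ge\frac12\left(\frac{|\Sigma|}{|S^{n-1}|}\right)^{\frac{n-2}{n-1}} .
\end{equation}
For $n=3$, it is due to Huisken and Ilmanen \cite{HI} when $\Sigma$ is connected, and to Bray \cite{Bray} in general. Bray's conformal flow was extended to $n\le7$ by Bray and Lee \cite{BL}. It was recently extended to all $n$ by Bi and Zhu \cite{BZ}, using the positive mass theorem of Brendle and Wang \cite{BW}. A spacetime version is given in \cite{OA1}.

In dimension three there is also an approach through potential theory. Miao \cite{Miao} studied the level sets of the capacitary function and proved
\[
\m\,\cc^{-1}\ge1-\Big(\frac1{16\pi}\int_\Sigma H^2\Big)^{1/2},
\]
where $\cc$ is the capacity of $\Sigma$. Agostiniani, Mantegazza, Mazzieri and Oronzio \cite{AMMO} derived \eqref{eq-RPI} from $p$-harmonic functions. These arguments apply the Gauss--Bonnet theorem to connected level sets. They require $n=3$, a connected boundary, and simple topology.

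When $n\ge4$, Euclidean space is only one of many Ricci-flat models at infinity. Every closed $(Y^{n-1},h)$ with $\Ric_h=(n-2)h$ gives a Ricci-flat cone, and a family of generalized Schwarzschild black holes (see \cite{GH}):
\begin{equation}\label{eq-model}
\Big(1+\frac{\m}{2r^{n-2}}\Big)^{\frac4{n-2}}(dr^2+r^2h),\qquad r^{n-2}\ge\frac{\m}2 .
\end{equation}
At such ends the mass can be negative, as LeBrun showed \cite{LeBrun}. It is nonnegative when the model has a parallel spinor compatible with a spin structure on $M$; see Nakajima \cite{Nak} and Dahl \cite{Dahl} for the ALE case. In this paper we prove the corresponding Penrose inequality, by a potential-theoretic argument that does not depend on dimension or topology.

By a \emph{model} $(N^n,g_0)$, $n\ge3$, we mean either a complete connected Ricci-flat manifold with Euclidean volume growth, or a Ricci-flat cone over a closed connected manifold. Let $r$ be the distance to a base point or to the vertex, and put
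\[
\omega=\lim_{\rho\to\infty}n\rho^{-n}\,|\{r\le\rho\}|>0 .
\]
Thus $\omega=|Y|$ for a cone. We make no assumption on curvature decay or on tangent cones.

Let $(M,g)$ be smooth, connected and complete, with compact nonempty boundary $\Sigma$ and scalar curvature $R$. We call it \emph{asymptotic to $N$} if the complement of a compact set in $M$ is identified with the complement of a bounded set in $N$, and $e=g-g_0$ satisfies
\begin{equation}\label{eq-decay}
e\to0\ \text{at}\ \infty,\qquad e\in L^{\frac{2n}{n-2}},\qquad\nabla^0e\in L^2,\qquad R\in L^1 .
\end{equation}
The first three conditions follow from the usual decay of order $\tau>\frac{n-2}2$. The mass is
\begin{equation}\label{eq-mass}
\m=\frac{1}{2(n-1)\omega}\Flux\big(\Div_0e-\nabla^0\tr_0e\big),
\end{equation}
where $\Flux$ is the flux at $\infty$, defined in Section \ref{sec-mass}.

Let $A$ be the infimum of the areas of hypersurfaces enclosing $\Sigma$. Thus $A=|\Sigma|$ if $\Sigma$ is outer-minimizing. Let $H$ be the mean curvature of $\Sigma$ with respect to the normal pointing into $M$.

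Our main result is Theorem \ref{thm-lower}. Suppose $H\le0$ and the Ricci curvature is bounded below by some constant; the latter is automatic if $\nabla^0e$ and $\nabla^0\nabla^0e$ are bounded. We show that, for each $\varepsilon>0$, there is a metric $g'$ on the same manifold, asymptotic to $N$ and with minimal boundary, such that $R_{g'}$ is a positive multiple of $R$ and
\begin{equation}\label{eq-intro-lower}
\m(g')\le\m(g)-\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}}+\varepsilon .
\end{equation}
No spin condition is needed here.

We combine this with Witten's argument \cite{Witten} under the condition
\begin{equation}\label{eq-spin}
\begin{gathered}
\text{$M$ has a spin structure whose restriction to the end}\\
\text{carries a $g_0$-parallel unit spinor.}
\end{gathered}
\end{equation}
If in addition $R\ge0$, Theorem \ref{thm-penrose} gives
\begin{equation}\label{eq-penrose}
\m\ge\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}} .
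\end{equation}
Models with a parallel spinor include $\mathbb C^k/\Gamma$ with $\Gamma\subset SU(k)$ acting freely on the sphere, and cones over simply connected Sasaki--Einstein, nearly K\"ahler and nearly parallel $G_2$ manifolds. They also include Joyce's quasi-ALE Calabi--Yau metrics \cite{Joyce} and Li's metric on $\mathbb C^3$ \cite{Li}.

As far as we know, \eqref{eq-penrose} is new already for ALE four-manifolds. These may be simply connected, so one cannot pass to an asymptotically flat cover. For $N=\R^n$ the inequality is known, and \eqref{eq-intro-lower} gives a short proof of it for smooth boundaries; see Remark \ref{rem-AF}.

In Section \ref{sec-rigid} we turn to the mass-to-capacity ratio. Theorem \ref{thm-cap} extends Bray's inequality $\m\ge\cc$ to the setting of \eqref{eq-penrose}. In Theorem \ref{thm-rigid} we deduce that equality in \eqref{eq-penrose} forces $(M,g)$ to be one of the spaces \eqref{eq-model}, provided $\Sigma$ is strictly outer-minimizing and the curvature is bounded.

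The construction behind \eqref{eq-intro-lower} is explicit. For $p$ near $1$, the $p$-capacitary function gives a divergence-free field $X=|X|\nu$ with $|X|<1$ and flux close to $A$. Apart from a cutoff, we pass to the metric
\[
\bar g=g+\frac{a}{1-a}\,\nu^\flat\otimes\nu^\flat,\qquad a=|X|^{\frac{n-2}{n-1}} .
\]
With this exponent, the quadratic form governing the conformal correction of the scalar curvature is a sum of squares. The conformal correction then lowers the mass by the Penrose term.

Changing the lapse of a foliation goes back to Bartnik \cite{B93}. Rank-one deformations also appear in the Jang equation approach of Bray and Khuri \cite{BK}. In \cite{OA2} they are combined with conformal changes to reduce the spacetime inequality to the Riemannian one. The use of $p\to1$ in place of inverse mean curvature flow is due to Moser \cite{Moser}, and our exponent was suggested by the flow proof of the Minkowski inequality; compare \cite{AFM}.

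\section{The mass at a Ricci-flat end}\label{sec-mass}

Throughout, $(M,g)$ is asymptotic to a model $N$, and
\[
\kappa=\frac{n-2}{n-1},\qquad\alpha=\frac n{n-1}=2-\kappa,\qquad2^*=\frac{2n}{n-2}.
\]
Integrals are taken with respect to $g$ unless another measure is shown. Compactly supported functions need not vanish on $\Sigma$.

Attach a collar to $M$ along $\Sigma$. For $F\subset M$, let $P(F)$ be the perimeter of the union of $F$ and the collar. Then $A=\inf P(F)$, taken over bounded $F$ containing a neighborhood of $\Sigma$.

Bounded sets in the model satisfy the sharp isoperimetric inequality
\begin{equation}\label{eq-iso}
P_{g_0}(F)^\alpha\ge n\,\omega^{\frac1{n-1}}|F|_{g_0}.
\end{equation}
This is due to Brendle \cite{Brendle} for complete manifolds with $\Ric\ge0$, and to Morgan and Ritor\'e \cite{MR} for cones with $\Ric\ge0$.

\begin{lma}\label{lem-sob}
\begin{enumerate}
\item[(i)] For $1\le q<n$ and compactly supported $f$, one has $\|f\|_{nq/(n-q)}\le C_q\|\nabla f\|_q$.
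\item[(ii)] $A>0$. For each $b<n\omega^{1/(n-1)}$ there is $v_0$ such that $P(F)^\alpha\ge b|F|$ for all bounded $F$ with $|F|\ge v_0$.
\end{enumerate}
\end{lma}

\begin{proof}
By \eqref{eq-iso} and a cutoff, $\|f\|_\alpha\le C\|\nabla f\|_1+C\|f\|_{L^1(K)}$ for a compact set $K$. If the last term could not be dropped, Rellich's theorem would produce a nonzero constant in $L^\alpha(M)$. This proves (i) for $q=1$. The other cases follow by taking powers of $|f|$.

By (i) and the trace inequality, $|\Sigma|\le CA$. For the last assertion, choose a smooth compact domain outside which $g$ is close to $g_0$. Removing it from $F$ changes the volume, and increases the perimeter, by at most a constant. Now apply \eqref{eq-iso}.
\end{proof}

We use two standard consequences of (i). Unit balls away from $\Sigma$ have volume bounded below. By Moser iteration, a nonnegative function in $L^{2^*}$ that is subharmonic near $\infty$ tends to $0$ at $\infty$.

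Let $\zeta_\rho=\min\{1,(2-r/\rho)_+\}$, extended by $1$ over the compact part of $M$. For a vector field $Z$ defined near $\infty$, set
\[
\Flux(Z)=-\lim_{\rho\to\infty}\int_Md\zeta_\rho(Z).
\]
The limit exists if $\Div Z\in L^1$. Since $\|\nabla\zeta_\rho\|_n$ is bounded, a field in $L^\alpha$ has zero flux. This applies to any product of an $L^{2^*}$ factor and an $L^2$ factor. In particular, the flux of an $L^2$ field is the same for all metrics satisfying \eqref{eq-decay}.

To see that \eqref{eq-mass} exists, we follow \cite{LL}. Let $\Gamma=\nabla-\nabla^0$ and $V^k=g^{ij}\Gamma^k_{ij}-g^{ik}\Gamma^j_{ij}$. As $g_0$ is Ricci-flat,
\[
\Div V=R+O(|\nabla^0e|^2)\in L^1,
\]
and $V$ differs from the field in \eqref{eq-mass} by $O(|e||\nabla^0e|)$.

Let $\HH=\{f\in L^{2^*}:\nabla f\in L^2\}$, with norm $\|\nabla f\|_2$. The cutoffs $\zeta_\rho$ show that compactly supported functions are dense in $\HH$.

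\begin{lma}\label{lem-conf}
Let $f\in1+\HH$ be smooth, positive, and harmonic near $\infty$. Then $f^{4/(n-2)}g$ is asymptotic to $N$, with mass
\[
\m-\frac{2}{(n-2)\omega}\Flux(\nabla f).
\]
\end{lma}

\begin{proof}
Since $|f-1|$ is subharmonic near $\infty$, we have $f\to1$. The new scalar curvature is $f^{-4/(n-2)}R$ near $\infty$, so \eqref{eq-decay} holds. Modulo $L^\alpha$, the field in \eqref{eq-mass} changes by $-\frac4\kappa\nabla f$.
\end{proof}

\section{Estimates for the $p$-capacitary function}\label{sec-p}

In this section and the next, we assume $\Ric\ge-Kg$ for a constant $K\ge0$.

For $1<p\le\frac32$, let $w=w_p$ minimize $\int_M|\nabla w|^p$ among functions in $L^{np/(n-p)}$ equal to $1$ on $\Sigma$. It exists by Lemma \ref{lem-sob}, is $p$-harmonic, and satisfies $0<w\le1$. By the regularity theory and the Hopf lemma for the $p$-Laplacian \cite{Lieb,Tolk}, $w$ is $C^1$ up to $\Sigma$, is smooth where $\nabla w\ne0$, and has $\nabla w\ne0$ on $\Sigma$.

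The gradient estimate of Wang and Zhang \cite{WZ} gives $|\nabla w|\le C(n,p,K)\,w$ at distance at least $1$ from $\Sigma$. Since $w\in L^{np/(n-p)}$ and unit balls have volume bounded below,
\begin{equation}\label{eq-wdecay}
w\to0\quad\text{and}\quad|\nabla w|\to0\quad\text{at }\infty .
\end{equation}
Testing the equation with functions of $w$ and using the coarea formula, we have, for a.e.\ $t\in(0,1)$,
\begin{equation}\label{eq-flux}
\F_p:=\int_\Sigma|\nabla w|^{p-1}=\int_{\{w=t\}}|\nabla w|^{p-1}=\int_M|\nabla w|^p .
\end{equation}

Where $\nabla w\ne0$, put $\eta=|\nabla w|^{-1}$ and $\nu=-\eta\nabla w$. Let $\II$ and $H$ be the second fundamental form and mean curvature of the level sets with respect to $\nu$. On $\Sigma$ this agrees with the earlier $H$. A superscript $T$ marks objects intrinsic to the level sets. The equation for $w$ and the variation formula for mean curvature read
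\begin{gather}
(p-1)\,\nu(\log|\nabla w|)=-H,\label{eq-pH}\\
\nu(H)=-\eta^{-1}\Delta^T\eta-|\II|^2-\Ric(\nu,\nu).\label{eq-ric}
\end{gather}

The next two lemmas are versions of estimates in \cite{Moser,KN} and \cite{FM}, respectively.

\begin{lma}\label{lem-grad}
There is $C$, independent of $p$, with $|\nabla w|\le C/(p-1)$. Hence
\[
\limsup_{p\to1}\ \sup_M|\nabla w_p|^{p-1}\le1 .
\]
\end{lma}

\begin{proof}
Let $d$ be the distance to $\Sigma$. Choose $d_0>0$ and $\Lambda\ge1/d_0$ so that $d$ is smooth and $|\Delta d|\le\Lambda$ on $\{d\le d_0\}$. The function
\[
\frac{e^{-\Lambda d/(p-1)}-e^{-\Lambda d_0/(p-1)}}{1-e^{-\Lambda d_0/(p-1)}}
\]
is $p$-subharmonic there, so it lies below $w$. Thus $|\nabla w|\le2\Lambda/(p-1)$ on $\Sigma$.

By \eqref{eq-wdecay}, $G=|\nabla w|/(1+w)$ attains its maximum. Suppose this happens at an interior point. By \eqref{eq-pH},
\[
\nu(\log G)=G-\frac H{p-1}.
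\]
At the maximum, the first and second derivative tests give $H=(p-1)G$ and $\nu(H)\ge0$. The restriction of $\eta$ to the level set has a minimum there, so $\Delta^T\eta\ge0$. Now \eqref{eq-ric} gives $H^2\le(n-1)K$, which bounds $(p-1)G$.
\end{proof}

\begin{lma}\label{lem-flux}
$\liminf_{p\to1}\F_p\ge A$.
\end{lma}

\begin{proof}
Let $q=\frac{p(n-1)}{n-p}$ and $J=\int_M|\nabla w^q|$. The coarea formula gives $J\ge A$. Note that $(q-1)\frac p{p-1}=q\alpha=\frac{np}{n-p}$. By H\"older's inequality $J$ is finite, and with Lemma \ref{lem-sob} (i),
\[
J^p\le q^p\F_p\Big(\int_Mw^{q\alpha}\Big)^{p-1}\le q^p\F_p\,(C_1J)^{\alpha(p-1)} .
\]
Hence $\F_p\ge q^{-p}C_1^{-\alpha(p-1)}A^{\frac{n-p}{n-1}}$, and the right side tends to $A$.
\end{proof}

For a constant $\lambda>0$, define
\[
X=-\lambda|\nabla w|^{p-2}\nabla w,\qquad\F=\lambda\F_p .
\]
The field $X$ is continuous, bounded, and weakly divergence-free, with flux $\F$. The constant $\omega$ enters our argument through the following estimate, proved by Talenti's method \cite{Tal}.

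\begin{lma}\label{lem-tal}
For fixed $p$ and $\lambda$, one has $X\in L^2$ and
\[
\limsup_{\epsilon\to0}\frac1{|\log\epsilon|}\int_{\{|X|\ge\epsilon\}}|X|^\alpha\le\frac{\F^\alpha}{(n-1)\,\omega^{1/(n-1)}} .
\]
\end{lma}

\begin{proof}
Let $\Psi(x)=\min\{x^\alpha,\epsilon^{\alpha-2}x^2\}$, so that $\Psi(x)=x^\alpha$ for $x\ge\epsilon$. Since $p\le\frac32$, the function $y\mapsto\Psi(\lambda y^{p-1})$ is increasing and concave.

For a.e.\ $t$, the critical points in $\{w=t\}$ have zero $(n-1)$-dimensional measure. Let $S(t)$ be the area of $\{w=t\}$, and let
\[
j(t)=\int_{\{w=t\}}|\nabla w|^{-1},\qquad v(t)=\int_t^1j\le|\{w>t\}| .
\]
With respect to the probability measure of density $(j|\nabla w|)^{-1}$ on $\{w=t\}$, the mean of $|\nabla w|$ is $S/j$. By \eqref{eq-flux}, the mean of $\lambda|\nabla w|^p$ is $\F/j$. Jensen's inequality gives first $\lambda(S/j)^{p-1}\le\F/S$, and then
\[
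\int_{\{w=t\}}\frac{\Psi(|X|)}{|\nabla w|}\le j\,\Psi\big(\lambda(S/j)^{p-1}\big)\le j\,\Psi(\F/S).
\]
Take $b$ and $v_0$ from Lemma \ref{lem-sob} (ii). Then $S\ge A$ always, and $S^\alpha\ge bv$ when $v\ge v_0$. Integrating in $t$, we obtain
\begin{align*}
\int_M\Psi(|X|)&\le v_0(\F/A)^\alpha+\int_{v_0}^\infty\Psi\big(\F(bv)^{-1/\alpha}\big)\,dv\\
&=\frac{\alpha\F^\alpha}{b}\,|\log\epsilon|+O(1)
\end{align*}
as $\epsilon\to0$. The integral converges because $\alpha<2$. Since $X$ is bounded, this shows $X\in L^2$. Letting $b\to n\omega^{1/(n-1)}$ gives the estimate.
\end{proof}

\section{Stretching the metric across the level sets}\label{sec-stretch}

Let $a$ be a smooth function with $0\le a<1$ and compact support in $\{\nabla w\ne0\}$. Put
\[
s=1-a=e^{-2\ell},\qquad\bar g=g+\frac as\,\nu^\flat\otimes\nu^\flat .
\]
Then $\bar g$ is a smooth metric, equal to $g$ near $\infty$, and $dV_{\bar g}=e^\ell dV_g$. Let $\bar R$ be its scalar curvature. The mean curvature of $\Sigma$ in $\bar g$ is $\bar H=e^{-\ell}H$. For $f\in\R+\HH$, define
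\begin{equation}\label{eq-E}
\E(f)=\int_M\Big[\frac4\kappa|df|^2_{\bar g}+(\bar R-R)f^2\Big]dV_{\bar g}-2\int_\Sigma\bar Hf^2 .
\end{equation}
Here $\frac4\kappa=\frac{4(n-1)}{n-2}$ is the coefficient in the conformal Laplacian.

\begin{prop}\label{prop-id}
One has
\begin{equation}\label{eq-id}
\E(f)=\int_M\Big[\frac4\kappa|df-f\beta|_{\bar g}^2+Uf^2\Big]dV_{\bar g}-2\int_\Sigma e^\ell Hf^2,
\end{equation}
where
\begin{align*}
\beta&=\frac{\kappa aH}{2s}\,\nu^\flat-\frac\kappa2\,(\nabla^T\ell)^\flat,\\
U&=a|\mathring{\II}|^2-\frac Hs\big(\nu(a)+\kappa aH\big)-2\la\nabla^T\ell,\nabla^T\log\eta\ra-\kappa|\nabla^T\ell|^2 ,
\end{align*}
and $\mathring{\II}$ is the traceless part of $\II$. Both $\beta$ and $U$ are smooth and compactly supported.
\end{prop}

\begin{proof}
Near a regular point, write $g=\eta^2dt^2+\gamma_t$ with $t=-w$. By \eqref{eq-ric} and the Gauss equation,
\[
R=R_{\gamma_t}-2\eta^{-1}\Delta^T\eta-2\nu(H)-H^2-|\II|^2 .
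\]
Passing to $\bar g$ replaces $\eta$, $\nu$, $\II$ by $e^\ell\eta$, $e^{-\ell}\nu$, $e^{-\ell}\II$. Since $\nu(a)=2s\,\nu(\ell)$, we get
\begin{align*}
\bar R-R={}&a\big(2\nu(H)+H^2+|\II|^2\big)+H\nu(a)\\
&-2\Delta^T\ell-2|\nabla^T\ell|^2-4\la\nabla^T\ell,\nabla^T\log\eta\ra .
\end{align*}
A field $Y$ tangent to the level sets has $\Div Y=\Div^TY+Y(\log\eta)$. Therefore
\begin{align*}
e^{-\ell}\Div(e^\ell\nabla^T\ell)&=\Delta^T\ell+|\nabla^T\ell|^2+\la\nabla^T\ell,\nabla^T\log\eta\ra,\\
e^{-\ell}\Div(e^\ell aH\nu)&=a\,\nu(H)+aH^2+\Big(1+\frac a{2s}\Big)H\nu(a).
\end{align*}
Let $Z=e^\ell(aH\nu-\nabla^T\ell)$. Using $|\II|^2-H^2=|\mathring{\II}|^2-\kappa H^2$, we find
\[
e^\ell(\bar R-R)=2\Div Z+e^\ell U_0,
\]
where
\[
U_0=a|\mathring{\II}|^2-\kappa aH^2-\frac Hs\nu(a)-2\la\nabla^T\ell,\nabla^T\log\eta\ra .
\]
Multiply by $f^2$ and integrate by parts. The outward normal of $M$ on $\Sigma$ is $-\nu$, and $e^{-\ell}+ae^\ell=e^\ell$. Hence
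\[
\E(f)=\int_Me^\ell\Big[\frac4\kappa|df|_{\bar g}^2+U_0f^2\Big]-4\int_Mf\,df(Z)-2\int_\Sigma e^\ell Hf^2 .
\]
Since $|df|_{\bar g}^2=s\,\nu(f)^2+|\nabla^Tf|^2$, we have
\[
4\,df(Z)=\frac8\kappa e^\ell\la df,\beta\ra_{\bar g},\qquad\frac4\kappa|\beta|^2_{\bar g}=\frac{\kappa a^2H^2}s+\kappa|\nabla^T\ell|^2=U_0-U .
\]
Completing the square gives \eqref{eq-id}.
\end{proof}

The factor $\nu(a)+\kappa aH$ vanishes when $a^{1/\kappa}\nu$ is divergence-free. This leads to the following choice of $a$.

\begin{prop}\label{prop-gain}
Suppose $H\le0$ on $\Sigma$. Given $\varepsilon>0$, one can choose $p$ and $a$ so that $U\ge0$ and
\[
\E(f)\ge(n-1)\,\omega\,(A/\omega)^\kappa-\varepsilon\qquad\text{for all }f\in1+\HH .
\]
\end{prop}

\begin{proof}
Fix $0<\lambda<\mu<1$. By Lemmas \ref{lem-grad} and \ref{lem-flux}, we may fix $p\in(1,\frac32]$ so that
\begin{equation}\label{eq-choice}
|X|\le\mu,\qquad\F\ge\lambda^2A,\qquad p-1\le1-\mu^\kappa .
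\end{equation}
Let $0<\delta<\min_\Sigma|X|$ with $\delta^\kappa\le\frac12$, and let $T\ge1$. Choose a smooth function $\chi$ on $\R$ with
\[
\chi=0\ \text{on}\ (-\infty,\log\delta-T-1],\quad\chi=1\ \text{on}\ [\log\delta,\infty),\quad0\le\chi'\le\frac1T .
\]
Set
\[
\sigma=\log|X|,\qquad a=e^{\kappa\sigma}\chi(\sigma).
\]
By \eqref{eq-wdecay}, $a$ is smooth, with compact support in $\{\nabla w\ne0\}$. We regard $a$, $s$ and $\ell$ also as functions of $\sigma$.

We first check the sign of $U$. By \eqref{eq-pH} and the definition of $X$,
\[
\nu(\sigma)=-H,\qquad\nabla\log\eta=-\frac{\nabla\sigma}{p-1}.
\]
Thus $\nu(a)+\kappa aH=-H|X|^\kappa\chi'$, and
\[
U=a|\mathring{\II}|^2+\frac{\chi'}s|X|^\kappa H^2+\ell'\Big(\frac2{p-1}-\kappa\ell'\Big)|\nabla^T\sigma|^2 .
\]
By \eqref{eq-choice},
\[
0\le\ell'=\frac{e^{\kappa\sigma}(\kappa\chi+\chi')}{2s}\le\frac1{1-\mu^\kappa}\le\frac1{p-1}.
\]
So each term of $U$ is nonnegative. Writing $Lf=\nu(f)-\frac{\kappa aH}{2s}f$, we deduce from \eqref{eq-id} that
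\begin{equation}\label{eq-Elow}
\E(f)\ge\int_{\{X\ne0\}}\Big[\frac4\kappa s^{1/2}(Lf)^2+s^{-3/2}\chi'|X|^\kappa H^2f^2\Big].
\end{equation}

Next we express the flux of $X$ through the two quantities in \eqref{eq-Elow}. Let $\theta(\sigma)$ solve
\[
\frac{\kappa a}{2s}\,\theta-\theta'=\chi',\qquad\theta=0\ \text{ for }\sigma\ge\log\delta .
\]
For $\sigma\le\log\delta$, this means
\[
\theta(\sigma)=\int_\sigma^{\log\delta}\chi'(y)\exp\Big(-\int_\sigma^y\frac{\kappa a}{2s}\Big)dy .
\]
Hence $0\le\theta\le1$, and $\theta$ equals a constant $\theta_0$ for $\sigma\le\log\delta-T-1$. Since $a\le e^{\kappa\sigma}$,
\[
\theta_0\ge\exp\Big(-\int_{-\infty}^{\log\delta}\frac{\kappa e^{\kappa\sigma}\,d\sigma}{2(1-e^{\kappa\sigma})}\Big)=(1-\delta^\kappa)^{1/2}.
\]
As a function on $M$, $\theta$ is smooth, vanishes near $\Sigma$, and equals $\theta_0$ near $\infty$.

Let $f\in1+\HH$. Then $\theta f\in\theta_0+\HH$ vanishes near $\Sigma$. Since $X$ is divergence-free and lies in $L^2$,
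\begin{equation}\label{eq-pair}
\theta_0\F=\int_M\la X,\nabla(\theta f)\ra=\int_{\{X\ne0\}}\big[\theta|X|\,Lf+\chi'|X|Hf\big].
\end{equation}
The first equality is the divergence theorem when $f=1$ near $\infty$, and follows in general by density. The second uses $\nu(\sigma)=-H$ and the equation for $\theta$.

Apply the Cauchy--Schwarz inequality to \eqref{eq-pair} and use \eqref{eq-Elow}. As $s\ge\frac12$ where $\theta\ne0$, and $2-\kappa=\alpha$, we obtain
\begin{align*}
(1-\delta^\kappa)\F^2&\le\E(f)\int_M\Big[\frac\kappa4s^{-1/2}\theta^2|X|^2+s^{3/2}\chi'|X|^\alpha\Big]\\
&\le\E(f)\left[\int_{\{|X|\le\delta\}}|X|^2+\frac1T\int_{\{|X|\ge\delta e^{-T-1}\}}|X|^\alpha\right].
\end{align*}
The last bracket does not depend on $f$. By Lemma \ref{lem-tal}, its upper limit, as $T\to\infty$ and then $\delta\to0$, is at most $\F^\alpha/\big((n-1)\omega^{1/(n-1)}\big)$. So, for suitable $\delta$ and $T$,
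\[
\inf_{1+\HH}\E\ge(n-1)\,\omega^{\frac1{n-1}}\F^\kappa-\frac\varepsilon2\ge(n-1)\,\omega\Big(\frac{\lambda^2A}\omega\Big)^\kappa-\frac\varepsilon2 .
\]
Taking $\lambda$ close to $1$ at the outset completes the proof.
\end{proof}

\section{Proof of the Penrose inequality}\label{sec-penrose}

\begin{thm}\label{thm-lower}
Let $(M^n,g)$, $n\ge3$, be asymptotic to a model $N$. Suppose the Ricci curvature is bounded below and $H\le0$ on $\Sigma$. Then, for every $\varepsilon>0$, there is a smooth metric $g'$ on $M$, asymptotic to $N$, such that
\begin{enumerate}
\item[(i)] $R_{g'}=f^{-4/(n-2)}R$ for a positive function $f$, and $\Sigma$ is minimal in $g'$;
\item[(ii)] near $\infty$, $f$ is $g$-harmonic, tends to $1$, and $g'=f^{4/(n-2)}g$;
\item[(iii)] $\displaystyle\m(g')\le\m(g)-\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}}+\varepsilon$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\bar g$ from Proposition \ref{prop-gain}, with $2(n-1)\omega\varepsilon$ in place of $\varepsilon$.

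We claim that $\E$ is coercive on $\HH$. If not, there are $f_j\in\HH$ with $\|df_j\|_2=1$ and $\E(f_j)\to0$. By \eqref{eq-id}, $df_j-f_j\beta\to0$ in $L^2$. Since $\beta$ has compact support, Rellich's theorem shows that a subsequence converges in $\HH$ to some $f\ne0$ with $df=f\beta$. This $f$ is smooth and locally constant near $\infty$. As $f\in L^{2^*}$, it vanishes somewhere. Integrating $df=f\beta$ along paths gives $f=0$, a contradiction.

Hence $\E$ has a minimizer $f$ on $1+\HH$. Replacing $f$ by $|f|$, we may assume $f\ge0$. It is smooth and solves
\[
-\frac4\kappa\Delta_{\bar g}f+(\bar R-R)f=0\ \text{ in }M,\qquad\frac2\kappa\,\bar\nu(f)+\bar Hf=0\ \text{ on }\Sigma,
\]
where $\bar\nu=e^{-\ell}\nu$. By the strong maximum principle and the Hopf lemma, $f>0$.

Let $g'=f^{4/(n-2)}\bar g$. The two equations give (i). Since $\bar g=g$ near $\infty$, (ii) holds and $\m(\bar g)=\m(g)$. Testing the equations with $\zeta_\rho f$, we find
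\[
\E(f)=\frac4\kappa\Flux(f\nabla f)=\frac4\kappa\Flux(\nabla f).
\]
By Lemma \ref{lem-conf}, $g'$ is asymptotic to $N$ and
\[
\m(g')=\m(g)-\frac{\E(f)}{2(n-1)\omega}.
\]
Proposition \ref{prop-gain} now gives (iii).
\end{proof}

\begin{thm}\label{thm-penrose}
Let $(M^n,g)$, $n\ge3$, be asymptotic to a model $N$, with Ricci curvature bounded below. Suppose $R\ge0$, $H\le0$ on $\Sigma$, and the spin condition \eqref{eq-spin} holds. Then
\[
\m\ge\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}} .
\]
\end{thm}

\begin{proof}
The metrics $g'$ of Theorem \ref{thm-lower} have nonnegative scalar curvature and minimal boundary. By Proposition \ref{prop-witten} in the Appendix, $\m(g')\ge0$. Let $\varepsilon\to0$.
\end{proof}

\begin{rem}\label{rem-AF}
Condition \eqref{eq-spin} was used only to get $\m(g')\ge0$, and any other positive mass theorem on $M$ serves equally well. For instance, if $g$ is asymptotically flat in the usual sense, then so is $g'$, by (ii). The positive mass theorem \cite{BW}, applied to the double of $(M,g')$ after smoothing the corner as in \cite{Mcorner}, then gives \eqref{eq-RPI} for smooth $\Sigma$ in all dimensions. The theorem of Bi and Zhu also allows singular boundaries, which we do not treat.
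\end{rem}

\begin{rem}
Some hypothesis such as \eqref{eq-spin} is necessary. Take one of LeBrun's scalar-flat ALE four-manifolds of negative mass \cite{LeBrun}. Multiply its metric by $(1+tG)^2$, where $G$ is a Green's function and $t>0$ is small, and remove a sufficiently small ball about the pole. The result has $R=0$, $H<0$ and $\m<0$.
\end{rem}

\begin{rem}
If $N$ is a cone, the spaces \eqref{eq-model} give equality in \eqref{eq-penrose}. The constant is also optimal for every complete model of bounded curvature. Let $G$ be a minimal Green's function of $N$, normalized to have flux $(n-2)\omega$. By Colding's gradient estimates \cite[Section 3]{Colding}, $|\nabla G|\,G^{-1/\kappa}$ is bounded, and its upper limit at $\infty$ is $n-2$.

Outside a small ball about the pole, the metric $(1+\frac\m2G)^{4/(n-2)}g_0$ has mass $\m$, $R=0$ and $H<0$. Given $\epsilon>0$, for large $\m$ we have
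\[
\Big(1+\frac\m2G\Big)^{2/\kappa}\ge(1-\epsilon)(2\m)^{1/\kappa}\frac{|\nabla G|}{n-2}.
\]
This follows from $(1+x)^2\ge4x$ outside a fixed compact set, and from $(1+x)^2\ge x^2$ inside it. Integrating over an enclosing hypersurface gives $A\ge(1-\epsilon)(2\m)^{1/\kappa}\omega$.
\end{rem}

\section{The mass-to-capacity ratio and the equality case}\label{sec-rigid}

Let $\phi\in\HH$ be the harmonic function with $\phi=1$ on $\Sigma$. It is positive and tends to $0$ at $\infty$. The capacity is defined by
\[
(n-2)\,\omega\,\cc=\int_M|\nabla\phi|^2=\int_\Sigma|\nabla\phi| .
\]
For asymptotically flat three-manifolds, the next result is due to Bray \cite{Bray}. His proof doubles $M$ and closes one end with a point, which would be singular here. We use a pair of spinors in place of the double.

\begin{thm}\label{thm-cap}
Let $(M,g)$ be asymptotic to a model $N$. Suppose $R\ge0$, $H\le0$ on $\Sigma$, and \eqref{eq-spin} holds. Then $\m\ge\cc$. If equality holds, then $(M,g)$ is isometric to \eqref{eq-model} for a closed connected $(Y,h)$ with $\Ric_h=(n-2)h$ and $|Y|=\omega$.
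\end{thm}

\begin{proof}
We begin with the conformal form of the refined Kato inequality; compare \cite{Hij}. If $\psi$ is a harmonic spinor, then, where $\psi\ne0$,
\begin{equation}\label{eq-kato}
\Delta|\psi|^\kappa=\kappa|\psi|^{\kappa-2}\Big(|Q|^2+\frac R4|\psi|^2\Big),
\end{equation}
with
\[
Q(Y)=\nabla_Y\psi-\frac1{n-1}\Big(Y\cdot\nabla\log|\psi|\cdot\psi+n\,Y(\log|\psi|)\,\psi\Big).
\]
Indeed, expanding the square gives $|Q|^2=|\nabla\psi|^2-\alpha|\nabla|\psi||^2$, and \eqref{eq-kato} follows from the Lichnerowicz formula. Thus $|\psi|^\kappa$ is subharmonic on $M$. Moreover, $Q/|\psi|$ is the covariant derivative of $\psi/|\psi|$ in the metric $|\psi|^{4/(n-1)}g$.

Let $\psi_\pm$ be the spinors of Proposition \ref{prop-witten}. Put
\[
\psi_1=\tfrac12(\psi_++\psi_-),\qquad\psi_2=\tfrac12(\psi_+-\psi_-),
\]
and
\[
y=|\psi_1|^2+|\psi_2|^2=\tfrac12\big(|\psi_+|^2+|\psi_-|^2\big).
\]
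On $\Sigma$ we have $\psi_+\perp\psi_-$, so $|\psi_1|=|\psi_2|$ there. Also $\nu(y)=-Hy\ge0$ on $\Sigma$. Let $\mathcal M$ be the measure with density $\Delta y$ on $M$ and density $\nu(y)$ on $\Sigma$. It is nonnegative, and by \eqref{eq-witten} its total mass is $(n-1)\omega\m$.

Set $z_i=|\psi_i|^\kappa$, $v_1=1-\frac\phi2$ and $v_2=\frac\phi2$. We claim that
\begin{equation}\label{eq-zv}
z_1\le v_1,\qquad z_2\le v_2 .
\end{equation}
The functions $z_i-v_i$ are subharmonic and agree on $\Sigma$. Their upper limits at $\infty$ are at most $0$, because $(|\psi_1|-1)_+$ and $|\psi_2|$ are subharmonic and lie in $L^{2^*}$. If \eqref{eq-zv} failed, both would attain a positive maximum at the same point of $\Sigma$. Since $v_1+v_2=1$, the Hopf lemma would give $\nu(z_1+z_2)<0$ there. But
\begin{equation}\label{eq-neumann}
\nu(z_1+z_2)=\tfrac\kappa2|\psi_1|^{\kappa-2}\nu(y)\ge0
\end{equation}
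at points of $\Sigma$ where $\psi_1\ne0$. This proves \eqref{eq-zv}.

Next we show that, for any constant $c$,
\begin{equation}\label{eq-imp}
y\le1-c\,\phi+o(\phi)\ \text{ at }\infty\quad\Longrightarrow\quad\m\ge c\,\kappa\,\cc .
\end{equation}
For regular values $t$ of $\phi$, let $I(t)=\int_{\{\phi=t\}}y|\nabla\phi|$. Green's formula gives
\[
I(t)=I(1)+\int(\phi-t)_+\,d\mathcal M .
\]
Hence $I(0^+)$ exists, and $I(0^+)-I(t)\le(n-1)\omega\m\,t$.

The function $k=|\psi_1|-1$ is bounded and lies in $\HH$. Testing $\Delta\phi=0$ with $k(1-\phi/t)_+$ gives
\[
\frac1t\int_{\{\phi<t\}}k|\nabla\phi|^2=\int_M(1-\phi/t)_+\la\nabla k,\nabla\phi\ra\to0\quad\text{as }t\to0 .
\]
Since $y\ge1+2k$, the coarea formula yields $I(0^+)\ge(n-2)\omega\cc$. Under the hypothesis in \eqref{eq-imp}, we also have $I(t)\le(1-ct+o(t))(n-2)\omega\cc$. Letting $t\to0$ proves \eqref{eq-imp}.

By \eqref{eq-zv}, $y\le v_1^{2/\kappa}+v_2^{2/\kappa}=1-\phi/\kappa+o(\phi)$. Therefore $\m\ge\cc$.

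Suppose $\m=\cc$. If $z_1\not\equiv v_1$, the superharmonic function $v_1-z_1$ is positive in the interior. It is then at least $\epsilon\phi$ near $\infty$, for some $\epsilon>0$. So \eqref{eq-imp} applies with some $c>1/\kappa$, which is impossible. Thus $z_1\equiv v_1$. It follows that $z_2=v_2$ on $\Sigma$, and $\nu(z_2-v_2)\ge0$ there by \eqref{eq-neumann}. The Hopf lemma gives $z_2\equiv v_2$.

By \eqref{eq-kato}, both metrics $g_i=v_i^{4/(n-2)}g$ carry a parallel spinor, so both are Ricci-flat. We finish with Brinkmann's argument \cite{Brink}. Write $g_2=u^{-2}g_1$, where $u=(v_1/v_2)^{2/(n-2)}$. With derivatives taken in $g_1$,
\[
(n-2)\,u\,\nabla^2u+\big(u\Delta u-(n-1)|\nabla u|^2\big)g_1=0 .
\]
Hence $\nabla^2u=b\,g_1$ and $|\nabla u|^2=2bu$ for some function $b$. Differentiating the second identity shows that $b$ is a positive constant, say $2/r_0^2$.

The function $\varrho=r_0\sqrt u$ is proper, takes its minimum $r_0$ exactly on $\Sigma$, and satisfies $|\nabla\varrho|=1$ and $\nabla^2\varrho^2=2g_1$. Therefore $g_1=d\varrho^2+\varrho^2h$ on $[r_0,\infty)\times\Sigma$, with $\Ric_h=(n-2)h$. Finally,
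\[
v_1^{-1}=1+\frac{v_2}{v_1}=1+\Big(\frac{r_0}\varrho\Big)^{n-2}.
\]
Comparing volume growth gives $|\Sigma|_h=\omega$. Since $\phi=2v_2$, we get $\m=\cc=2r_0^{n-2}$. So $g$ has the form \eqref{eq-model}.
\end{proof}

We call $\Sigma$ \emph{strictly outer-minimizing} if $P(F)>|\Sigma|$ whenever $0<|F|<\infty$.

\begin{thm}\label{thm-rigid}
In Theorem \ref{thm-penrose}, suppose also that the curvature of $g$ is bounded and $\Sigma$ is strictly outer-minimizing. If equality holds, then $(M,g)$ is isometric to \eqref{eq-model} for a closed connected $(Y,h)$ with $\Ric_h=(n-2)h$ and $|Y|=\omega$.
\end{thm}

\begin{proof}
By Theorem \ref{thm-cap}, it suffices to show $\cc\ge\m$. As in \cite{Bray}, we vary the metric by the capacitary potential. For $t>0$, let $g_t=(1+t\phi)^{4/(n-2)}g$. This metric has nonnegative scalar curvature and negative boundary mean curvature. By Lemma \ref{lem-conf}, its mass is $\m+2t\cc$.

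The curvature and volume bounds give harmonic coordinates of uniform size near $\infty$. By Schauder estimates, $\nabla\phi$ and $\nabla^2\phi$ are bounded. So $g_t$ has bounded Ricci curvature, and Theorem \ref{thm-penrose} applies to it.

Choose bounded neighborhoods $F_t$ of $\Sigma$ with $P_{g_t}(F_t)\le A(g_t)+t^2$. Then $P(F_t)\to|\Sigma|=A$ as $t\to0$, and the volumes $|F_t|$ are bounded by Lemma \ref{lem-sob}. Any $L^1_{loc}$ subsequential limit $F$ has finite volume and $P(F)\le|\Sigma|$, so it is a null set. By lower semicontinuity of weighted perimeter,
\[
\liminf_{t\to0}\int_{\partial^*F_t}\phi\ge\int_\Sigma\phi=A .
\]
Since $(1+t\phi)^{2/\kappa}\ge1+\frac2\kappa t\phi$, it follows that $A(g_t)\ge(1+\frac2\kappa t-o(t))A$. Theorem \ref{thm-penrose} and the assumed equality now give
\[
\m+2t\cc\ge(1+2t-o(t))\,\m .
\]
Hence $\cc\ge\m$.
\end{proof}

\appendix

\section{Witten's argument at a Ricci-flat end}

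Here we verify that the argument of \cite{Witten,B86} applies under \eqref{eq-decay} and \eqref{eq-spin}. Identify the spinor bundles of $g$ and $g_0$ near $\infty$ through the positive square root of $g_0^{-1}g$. Let $\psi_0$ be the $g_0$-parallel unit spinor, cut off so that it is supported in the end and vanishes near $\Sigma$. Let $D$ be the Dirac operator of $g$, and let $\nu$ be the unit normal of $\Sigma$ pointing into $M$.

\begin{prop}\label{prop-witten}
Suppose $R\ge0$, $H\le0$ on $\Sigma$, and \eqref{eq-spin} holds. Then there are smooth spinors $\psi_\pm$ with
\[
D\psi_\pm=0,\qquad|\psi_\pm-\psi_0|\in\HH,\qquad i\nu\cdot\psi_\pm=\pm\psi_\pm\ \text{ on }\Sigma .
\]
They satisfy $\nu(|\psi_\pm|^2)=-H|\psi_\pm|^2$ on $\Sigma$, and
\begin{equation}\label{eq-witten}
\int_M\Big(|\nabla\psi_\pm|^2+\frac R4|\psi_\pm|^2\Big)-\frac12\int_\Sigma H|\psi_\pm|^2=\frac{(n-1)\omega}2\,\m .
\end{equation}
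In particular, $\m\ge0$.
\end{prop}

\begin{proof}
Let $\mathcal W(\psi)$ denote the quadratic form on the left of \eqref{eq-witten}. Define a vector field $W$ by $\la W,Y\ra=\operatorname{Re}\la\nabla_Y\psi+Y\cdot D\psi,\psi\ra$. The Lichnerowicz formula says
\[
\Div W=|\nabla\psi|^2+\frac R4|\psi|^2-|D\psi|^2 .
\]
On $\Sigma$, the operator $B=\nabla_\nu+\nu\cdot D$ is tangential. With $J=i\nu\cdot$, a self-adjoint involution, it satisfies $BJ+JB=-HJ$. So either boundary condition gives $\la W,\nu\ra=-\frac12H|\psi|^2$. For harmonic $\psi$, this is the stated formula for $\nu(|\psi|^2)$.

Near $\infty$ we have $|\nabla\psi_0|\le C|\nabla^0e|$. For $\psi=\psi_0$, the pointwise computation in \cite{B86} gives
\[
W=\tfrac14\big(\Div_0e-\nabla^0\tr_0e\big)+O(|e||\nabla^0e|).
\]
That computation needs only a $g_0$-orthonormal frame which is parallel at the given point. Consequently, if $\xi$ is compactly supported and satisfies one of the boundary conditions, then
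\begin{equation}\label{eq-W}
\begin{split}
\mathcal W(\xi)&=\|D\xi\|_2^2,\\
\mathcal W(\psi_0+\xi)&=\|D(\psi_0+\xi)\|_2^2+\frac{(n-1)\omega}2\,\m .
\end{split}
\end{equation}

Fix the sign, and let $\mathcal S$ be the completion of these $\xi$ in the norm $\mathcal W^{1/2}$. By Kato's inequality and Lemma \ref{lem-sob}, its elements satisfy $|\xi|\in\HH$. Both identities in \eqref{eq-W} extend to $\mathcal S$, so $D:\mathcal S\to L^2$ is an isometric embedding.

Let $\varphi\in L^2$ be orthogonal to its range. Then $\varphi$ is a weak solution of $D\varphi=0$ with the boundary condition of opposite sign. These local boundary conditions are elliptic, so $\varphi$ is smooth up to $\Sigma$ \cite{BB}. By \eqref{eq-W},
\[
\mathcal W(\zeta_\rho\varphi)=\int_M|\nabla\zeta_\rho|^2|\varphi|^2\to0 .
\]
Thus $\varphi$ is parallel and square integrable, and so $\varphi=0$. We may therefore solve $D\xi=-D\psi_0$ in $\mathcal S$. The spinor $\psi_\pm=\psi_0+\xi$ is smooth by the same regularity theory, and \eqref{eq-W} gives \eqref{eq-witten}.
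\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo and L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. 244 (2022).

\bibitem{AMMO} V. Agostiniani, C. Mantegazza, L. Mazzieri and F. Oronzio, \emph{Riemannian Penrose inequality via nonlinear potential theory}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2025).

\bibitem{BB} C. B\"ar and W. Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. 17 (2012).

\bibitem{B86} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{B93} R. Bartnik, \emph{Quasi-spherical metrics and prescribed scalar curvature}, J. Differential Geom. 37 (1993).

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.

\bibitem{Bray} H. Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001).

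\bibitem{BK} H. Bray and M. Khuri, \emph{P.D.E.'s which imply the Penrose conjecture}, Asian J. Math. 15 (2011).

\bibitem{BL} H. Bray and D. Lee, \emph{On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. 148 (2009).

\bibitem{Brendle} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{Brink} H. W. Brinkmann, \emph{Einstein spaces which are mapped conformally on each other}, Math. Ann. 94 (1925).

\bibitem{Colding} T. H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. 209 (2012).

\bibitem{Dahl} M. Dahl, \emph{The positive mass theorem for ALE manifolds}, Banach Center Publ. 41 (1997).

\bibitem{FM} M. Fogagnolo and L. Mazzieri, \emph{Minimising hulls, $p$-capacity and isoperimetric inequality on complete Riemannian manifolds}, J. Funct. Anal. 283 (2022).

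\bibitem{GH} G. Gibbons and S. Hartnoll, \emph{Gravitational instability in higher dimensions}, Phys. Rev. D 66 (2002).

\bibitem{Hij} O. Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys. 104 (1986).

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).

\bibitem{Joyce} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{KN} B. Kotschwar and L. Ni, \emph{Local gradient estimates of $p$-harmonic functions, $1/H$-flow, and an entropy formula}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{LeBrun} C. LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. 118 (1988).

\bibitem{LL} D. Lee and P. LeFloch, \emph{The positive mass theorem for manifolds with distributional curvature}, Comm. Math. Phys. 339 (2015).

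\bibitem{Li} Y. Li, \emph{A new complete Calabi--Yau metric on $\mathbb C^3$}, Invent. Math. 217 (2019).

\bibitem{Lieb} G. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988).

\bibitem{Mcorner} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. 6 (2002).

\bibitem{Miao} P. Miao, \emph{Mass, capacitary functions, and the mass-to-capacity ratio}, arXiv:2207.03467.

\bibitem{MR} F. Morgan and M. Ritor\'e, \emph{Isoperimetric regions in cones}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{Moser} R. Moser, \emph{The inverse mean curvature flow and $p$-harmonic functions}, J. Eur. Math. Soc. 9 (2007).

\bibitem{Nak} H. Nakajima, \emph{Self-duality of ALE Ricci-flat $4$-manifolds and positive mass theorem}, Adv. Stud. Pure Math. 18-I (1990).

\bibitem{OA1} OpenAI, \emph{The spacetime Penrose inequality and enclosing area}, preprint (2026), github.com/openai/math.

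\bibitem{OA2} OpenAI, \emph{Boundary graph deformations for the spacetime Penrose inequality}, preprint (2026), github.com/openai/math.

\bibitem{Tal} G. Talenti, \emph{Nonlinear elliptic equations, rearrangements of functions and Orlicz spaces}, Ann. Mat. Pura Appl. 120 (1979).

\bibitem{Tolk} P. Tolksdorf, \emph{On the Dirichlet problem for quasilinear equations in domains with conical boundary points}, Comm. Partial Differential Equations 8 (1983).

\bibitem{WZ} X. Wang and L. Zhang, \emph{Local gradient estimate for $p$-harmonic functions on Riemannian manifolds}, Comm. Anal. Geom. 19 (2011).

\bibitem{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981).

\end{thebibliography}

\end{document}
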